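\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\divi}{div}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}

\begin{document}

\title[The dimension inequality for isolated singularities]
{The dimension inequality fails for isolated complete intersection
singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ and $N$ be finitely generated modules over a local ring $R$ whose
supports meet only at the closed point. Peskine and Szpiro conjectured that
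$\dim M+\dim N\leq\dim R$ when $M$ has finite projective dimension.
Counterexamples over reducible rings were found recently. We show that the
inequality fails over a five-dimensional isolated complete intersection
singularity, which is in particular a Gorenstein factorial domain. We also show
that no isolated complete intersection singularity of smaller dimension carries
such an example.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $(R,\m)$ be a Noetherian local ring. Let $M$ and $N$ be nonzero finitely
generated $R$-modules such that $M\otimes_RN$ has finite length. When $R$ is
regular, Serre~\cite{S} proved the \emph{dimension inequality}
\[
\dim M+\dim N\leq\dim R.
\]
Peskine and Szpiro~\cite{PS1} conjectured that it holds over every $R$ as soon
as $M$ has finite projective dimension. They proved this for graded modules
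over standard graded algebras~\cite{PS2}. Hochster~\cite{H} proved it for
hypersurfaces in equicharacteristic or unramified regular local rings, and
Dao~\cite{D} developed his method further. Foxby~\cite{Fo} treated modules of
grade one.

\subsection{}
The general conjecture was recently disproved by Ma; see~\cite[Section~1]{KC}
for an account. His ring is obtained by gluing a smooth threefold to a quadric
cone along a surface, and his construction uses the module of Dutta, Hochster,
and McLaughlin~\cite{DHM}. KC~\cite{KC} then gave an example in which both
modules have finite projective dimension, and another over a Gorenstein ring
with two irreducible components. These rings are reducible and singular in
codimension one. The modules are built by patching resolutions on the
components.

\subsection{Isolated complete intersection singularities}
Such a gluing is not available for an isolated complete intersection
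singularity. These rings are very close to regular rings. In dimension at least
four they are factorial~\cite[XI, Corollaire~3.14]{SGA2}, and over $\C$ the
link of an $n$-dimensional one is $(n-2)$-connected. Our main result is that
the conjecture is false even for this class.

\begin{ThmA}
There is a five-dimensional complete intersection
\[
R=\C[w_1,w_2,w_3,t_1,\dots,t_8]_{(w,t)}/(f_1,\dots,f_6)
\]
with an isolated singularity, and a finitely generated $R$-module $M$ of finite
projective dimension, with the following property. For $N=R/(t_1,\dots,t_8)$,
the module $M\otimes_RN$ has finite length and
\[
\dim M+\dim N=3+3>5=\dim R.
\]
\end{ThmA}

The same holds after completion. To our knowledge this is the first
counterexample over an isolated complete intersection singularity. We do not
claim that $N$ has finite projective dimension, nor that six is the smallest
possible codimension.

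\subsection{Rational equivalence}
Roberts and Srinivas~\cite{RS} showed how to produce modules of finite
projective dimension from the localization theorem of Thomason and
Trobaugh~\cite{TT}. We use their method to reduce Theorem A to a statement about
the Chow group $A_3(R)$. Let $W=\Spec N$.

\begin{ThmB}
The ring $R$ in Theorem A carries a nonzero effective three-dimensional cycle
which is zero in $A_3(R)$ and whose support meets $W$ only at the closed point.
\end{ThmB}

Here is the idea. Write $\alpha\succeq\beta$ if $\alpha-\beta$ is rationally
equivalent to an effective cycle which meets $W$ at most at the closed point. We
construct two effective cycles $\alpha\neq0$ and $\beta$, both meeting $W$ only
there, such that
\[
d\alpha\succeq\beta\succeq(r-1)\alpha.
\]
The first relation takes place on the tangent cone of $R$, and the constant $d$
comes from elimination theory. The second uses the higher order terms of the
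equations $f_i$, which are products of many factors. We can make $r$ as large as
we like without changing $d$. Taking $r=d+2$ gives $0\succeq\alpha$, which
proves Theorem B.

\subsection{}
The dimension in Theorem A is optimal. This follows quickly from classical
theorems of MacRae and Grothendieck.

\begin{ThmC}
Let $R$ be a complete intersection local ring of dimension at most four with an
isolated singularity. Then the dimension inequality holds whenever $M$ has
finite projective dimension.
\end{ThmC}

\subsection{Plan of the paper}
In Section 2 we construct the tangent cone and prove the first relation.

In Section 3 we define $R$ and show that its singularity is isolated.

In Section 4 we prove the second relation and Theorem B.

In Section 5 we prove Theorems A and C.

\section{The tangent cone}

In this section we construct a five-dimensional cone $Y$ and a family of quadric
sections of it. Then we compare two kinds of divisors on each quadric section.

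\subsection{}
We work in $\A^{11}$ with coordinates $w_1,w_2,w_3,t_1,\dots,t_8$, and put
$W=\{t=0\}$. We say that a subscheme or a cycle \emph{avoids $W$} if its support
meets $W$ at most at the origin. A line always means a line through the origin.
For a subset $Z$ which is stable under scaling, $\overline Z$ is the image of
$Z\setminus0$ in $\PP^{10}$. Intersections of subschemes are scheme-theoretic,
and $[Z]$ is the cycle of a subscheme $Z$. We use the bilinear dot product and
the cross product on triples.

For $j=1,2,3$, let $x_j$ be a triple of quadratic forms in all the variables,
and let $y_j$, $y_j'$ be triples of linear forms in $t$. Define
\[
F_j=x_j\cdot y_j,\qquad F_j'=x_j\cdot y_j',\qquad n_j=y_j\times y_j'.
\]
Let $Y$ be the zero scheme of the six cubics $F_j,F_j'$. It contains $W$. Put
\[
S_j=\{p\in Y\setminus0: x_j=n_j=0\},\qquad
D=\{p\in Y\setminus W: n_1=n_2=n_3=0\},
\]
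and $S=S_1\cup S_2\cup S_3$.

\begin{Lemma}\label{cone}
For a general choice of $x_j,y_j,y_j'$ the following hold.
\begin{enumerate}
\item No triple $x_j$ vanishes at a point of $W\setminus0$.
\item The six differentials $dF_j,dF_j'$ are independent at every point of
$Y\setminus(S\cup0)$.
\item The $\overline S_j$ are disjoint smooth projective curves. At a point of
$S_j$ the vectors $y_j,y_j'$ span a one-dimensional space, and every relation
among the six differentials has the form
\[
\mu\,dF_j+\mu'\,dF_j'=0\quad\text{with}\quad\mu y_j+\mu'y_j'=0.
\]
The triple $y_j$ vanishes at only finitely many points of $\overline S_j$.
\item $\dim\overline D\leq1$ and $D\cap S=\emptyset$.
\item The differentials $dF_1,dF_2,dF_3$ are independent at every point outside
$W$ where $F_j=0$ and $x_j\neq0$ for all $j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Three general conics have no common point, which gives (1). At a point of
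$W\setminus0$ we have $dF_j=x_j\cdot dy_j$ and $dF_j'=x_j\cdot dy_j'$. As the
$y_j,y_j'$ vary, these are six arbitrary elements of the span of
$dt_1,\dots,dt_8$. Their dependence is a condition of codimension three. Since
$\dim\overline W=2$, statement (2) holds along $W$.

Consider the map
\[
\Phi=(x_j,y_j,y_j')_{j=1,2,3}:\A^{11}\setminus W\longrightarrow(\A^9)^3.
\]
Its value at a fixed point is a surjective linear function of the coefficients
of the forms. By generic smoothness, a general $\Phi$ is transverse to any given
finite list of smooth locally closed subvarieties. The preimages of the
subvarieties below are stable under scaling and do not contain the origin.
Hence they are empty when the codimension is at least $11$.

The variety $B=\{x\cdot y=x\cdot y'=0\}\subset\A^9$ has three strata. The first
is $B_0$, where $x\neq0$ or $y\times y'\neq0$. The two equations have
independent differentials there. The second is $B_1$, where $x=0$ and $y,y'$
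span a one-dimensional space. It is smooth of codimension $5$. The third is the
origin. The product $B_0^3$ has codimension $6$, a product of one $B_1$ and two
copies of $B_0$ has codimension $9$, and all other products of strata have
codimension at least $12$. This proves (2). It also shows that the $S_j$ are
disjoint smooth surfaces, and that $y_j,y_j'$ span a one-dimensional space on
$S_j$.

At a point of $S_j$, transversality shows that the three entries of $dx_j$ and
the four differentials $dF_l,dF_l'$ with $l\neq j$ are independent. Since
$dF_j=y_j\cdot dx_j$ and $dF_j'=y_j'\cdot dx_j$ there, the relations are as
stated. The locus $y=0$ has codimension one in $B_1$, which finishes (3).

The locus $B'=B\cap\{y\times y'=0\}$ has codimension $3$ in $\A^9$. So $(B')^3$
has codimension $9$ and $B_1\times B'\times B'$ has codimension $11$.
Stratifying these sets gives (4). For (5) use $\{x\cdot y=0,\ x\neq0\}^3$.
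\end{proof}

\subsection{The quadric sections}\label{data}
We fix forms as in Lemma~\ref{cone}. Choose $j\in\{1,2,3\}$, a number $s\in\C$,
a triple $a$ of linear forms in all the variables, and a vector $b\in\C^3$.
Define
\begin{gather*}
\eta=y_j'+sy_j,\qquad v=x_j+a\times\eta,\qquad z=b\cdot v,\\
V=Y\cap\{v=0\},\qquad T=Y\cap\{z=0\}.
\end{gather*}
Thus $v$ is a triple of quadrics and $V\subset T$. Note that
$v\cdot\eta=F_j'+sF_j$.

\begin{Lemma}\label{quadric}
Fix $j$ and a finite set $\Sigma\subset\overline S$. One can choose $s,a,b$ so
that the following hold.
\begin{enumerate}
\item $V$ is generically reduced of pure dimension three, and meets $W\cup D$
only at the origin.
\item The zeros of $z$ on $\overline S$ are simple and lie outside $\Sigma$.
\item Outside finitely many lines, $dz$ and the six differentials $dF_l,dF_l'$
are independent on $Y\cap\{z=0\}$.
\end{enumerate}
A general linear form $z_0$ in $t$ also satisfies \textup{(2)} and \textup{(3)}.
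\end{Lemma}

\begin{proof}
Locally on $\overline S_j$ write $y_j=\sigma\nu$ and $y_j'=\sigma'\nu$, where
$\nu$ is nowhere zero. Then $[\sigma:\sigma']$ is a morphism to $\PP^1$. For
general $s$ the zeros of $\sigma'+s\sigma$ are simple and form a finite set $P$
disjoint from $\Sigma$. These are exactly the points of $\overline Y$ where
$x_j=\eta=0$.

On $Y'=Y\cap\{\eta\neq0\}$, the triple $v$ is a section of the rank two bundle
$\eta^\perp$. For $p\in Y'$ the linear map $a\mapsto a(p)\times\eta(p)$ is onto
$\eta(p)^\perp$. Hence, for general $a$, the section $v$ is transverse to zero
on $Y'\setminus S$. It has no zeros on $Y'\cap(S\cup D)$, because
$\overline S\cup\overline D$ has dimension at most one. We may also assume that
$a\times\nu\neq0$ at the points of $P$.

On $Y\setminus Y'$, which contains $W$, we have $v=x_j$. So the zeros of $v$
there are the origin and the lines over $P$. These lines meet $W\cup D$ only at
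the origin by Lemma~\ref{cone}. The identity $v\cdot\eta=F_j'+sF_j$ shows that
$V$ is defined by eight equations, so each of its components has dimension at
least three. This proves (1).

Now let $b$ be general. On $\overline S$ the base locus of the linear system
spanned by the entries of $v$ is $P$. It is reduced, because
$v=(\sigma'+s\sigma)\,a\times\nu$ near $P$. Bertini's theorem gives (2). It also
gives the independence in (3) outside $V\cup S$. By (2), the set $S\cap\{z=0\}$
lies in finitely many lines. At a point $p\neq0$ of $V\setminus S$, the
differential $dv$ maps the tangent space of $Y$ onto $\eta(p)^\perp$. Therefore
$dz$ vanishes on that tangent space only if $\eta(p)$ is proportional to $b$.
The general fibre of $\eta:\overline V\setminus P\to\PP^2$ is finite, since
$\overline V$ is a surface. This proves (3).

For $z_0$, Bertini's theorem applies outside $W$. At a point of $W\setminus0$,
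the condition that $dz_0$ lie in the span of the $dF_l,dF_l'$ has codimension
two in the space of linear forms in $t$. For general $z_0$ it holds at only
finitely many points of $\overline W$.
\end{proof}

The point of the next proposition is that the integer $d$ does not depend on the
quadric section.

\begin{Proposition}\label{first}
There is an integer $d\geq1$ with the following property. Let $j,s,a,b$ satisfy
Lemma~\ref{quadric}\textup{(1)} and \textup{(3)}, and put $Z_l=T\cap\{x_l=0\}$
for $l=1,2,3$. Then each $Z_l$ has pure dimension three and avoids $W$, and
there is a rational equivalence on $T$
\[
d\,([Z_1]+[Z_2]+[Z_3])\sim[V]+E,
\]
where $E$ is an effective cycle which avoids $W$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{quadric}(3), $T$ is a four-dimensional complete intersection whose
singular locus has dimension at most one. It is normal, and it is integral
because it is a cone. The intersection $T\cap W$ has dimension at least two,
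while $Z_l$ avoids $W$ by Lemma~\ref{cone}(1). Hence $Z_l\neq T$. Since
$F_l,F_l'\in(x_l)$, the scheme $Z_l$ is defined by eight equations. It contains
the origin, so it is nonempty of pure dimension three.

On $T$ we have
\[
x_l\times n_l=(x_l\cdot y_l')\,y_l-(x_l\cdot y_l)\,y_l'=0.
\]
So there is a rational function $u_l$ on $T$, regular outside $Z_l$, such that
$n_l=u_lx_l$. This equation bounds the polar divisor of $u_l$ by $[Z_l]$. It
also shows that $u_l=0$ on $(T\cap W)\setminus0$.

For $c=(c_1,c_2,c_3)\in\C^3$ consider the system
\begin{equation}\label{system}
F_l=F_l'=0,\qquad v=0,\qquad n_l-c_lx_l=0\qquad(l=1,2,3).
\end{equation}
Because $n_l$ and $x_l$ are both quadratic, it consists of six cubic forms and
twelve quadratic forms in eleven variables. By elimination theory, there is a
finite list of universal polynomials in the coefficients of such a system which
vanish simultaneously exactly when the system has a nonzero solution. Choose $d$
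so that their degrees are at most $d-1$.

For $c=0$, a solution of \eqref{system} lies in $V\cap(W\cup D)$, so it is zero.
The coefficients of \eqref{system} have degree at most one in $c$. We obtain a
polynomial $\varphi(c)$ of degree at most $d-1$, with $\varphi(0)=1$, which
vanishes whenever \eqref{system} has a nonzero solution.

The rational function $g=\varphi(u_1,u_2,u_3)$ is regular outside
$Z_1\cup Z_2\cup Z_3$, and its polar divisor is at most $(d-1)\sum_l[Z_l]$. It
equals $1$ on $(T\cap W)\setminus0$, so it is nonzero. It vanishes at every
point $p\in V$ outside the $Z_l$, because $p$ solves \eqref{system} for
$c_l=u_l(p)$. Since $V$ is generically reduced, the divisor
\[
E=\divi(g)+d\sum_l[Z_l]-[V]
\]
is effective. Each of its three terms avoids $W$.
\end{proof}

\section{The singularity}

We add higher order terms to the equations of $Y$. They vanish on $W$ and on
many quadric sections, and they make the singularity isolated.

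\subsection{}\label{ring}
Let $r=d+2$. Let $I$ be a set with $3r$ elements, with a map
$j:I\to\{1,2,3\}$ whose fibres have $r$ elements each. Let
$\Sigma_0\subset\overline S$ be the finite set formed by the zeros of $y_l$ on
$\overline S_l$ for $l=1,2,3$.

Apply Lemma~\ref{quadric} repeatedly. We obtain a linear form $z_0$ in $t$ and,
for each $i\in I$, a quadric $z_i$ as in~\ref{data} with $j=j(i)$. By enlarging
$\Sigma$ at each step, we arrange that the zeros of
\[
\psi=z_0\prod_{i\in I}z_i
\]
on $\overline S$ are simple and lie outside $\Sigma_0$. Write $V_i$, $T_i$,
$Z_{l,i}$, and $E_i$ for the objects attached to $z_i$ in Section 2.

For $\lambda\in(\C^*)^3$ define
\[
X=\{F_l=0,\ F_l'+\lambda_l\psi=0\ \text{ for }l=1,2,3\}\subset\A^{11},
\qquad R=\mathcal O_{X,0}.
\]
The scheme $X$ contains $W$ and all the $T_i$.

\begin{Proposition}\label{isolated}
For general $\lambda$, the six equations of $X$ have independent differentials
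at all but finitely many points of $X$. In particular $R$ is a five-dimensional
complete intersection with an isolated singularity, and it is factorial.
\end{Proposition}

\begin{proof}
On the locus $\psi\neq0$ of $X$, every $F_l'$ is nonzero. So this locus lies
outside $W$ and every $x_l$ is nonzero on it. It is the fibre over $-\lambda$ of
the map
\[
(F_1'/\psi,F_2'/\psi,F_3'/\psi):
\{\psi\neq0,\ F_l=0,\ x_l\neq0\text{ for all }l\}\longrightarrow\A^3.
\]
Lemma~\ref{cone}(5) and generic smoothness prove the assertion on this locus.

Now let $p\neq0$ be a point of $X$ with $\psi(p)=0$. Then $p\in Y$. A relation
among the differentials at $p$ has the form
\begin{equation}\label{relation}
\sum_l(\mu_l\,dF_l+\mu_l'\,dF_l')+\kappa\,d\psi=0,\qquad
\kappa=\sum_l\mu_l'\lambda_l.
\end{equation}

Suppose that $p\in S_j$. The $dF_l,dF_l'$ vanish on the tangent space of $S_j$,
and $d\psi$ does not. Hence $\kappa=0$. By Lemma~\ref{cone}(3), only
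$\mu_j,\mu_j'$ can be nonzero, and $\mu_jy_j+\mu_j'y_j'=0$. Now $\kappa=0$ gives
$\mu_j'=0$. Since $\psi$ has no zero in $\Sigma_0$, we have $y_j(p)\neq0$, so
$\mu_j=0$.

Suppose that $p\notin S$. By Lemma~\ref{cone}(2), a nontrivial relation
\eqref{relation} forces $d\psi$ to be a nonzero element of the span of the
$dF_l,dF_l'$. Then exactly one factor of $\psi$ vanishes at $p$, and its
differential lies in that span. By Lemma~\ref{quadric}(3), the point $p$ lies on
one of finitely many lines. Let $p_0\notin S$ be a nonzero point of such a line.
At $\rho p_0$ the Jacobian matrix of $X$ has the form
\[
\rho^2\,(J+\rho^{\deg\psi-3}J'),
\]
where $J$ is the Jacobian matrix of $Y$ at $p_0$ and $J'$ is independent of
$\rho$. Since $J$ has rank six and $\deg\psi>3$, this matrix has rank six for
all but finitely many $\rho$.

Finally, a complete intersection local ring which is regular in codimension at
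most three is factorial~\cite[XI, Corollaire~3.14]{SGA2}.
\end{proof}

\section{Proof of Theorem B}

We show that each $V_i$ is rationally equivalent on $\Spec R$ to a cycle
containing many of the $Z_{l,h}$. Then we combine this with
Proposition~\ref{first}.

\subsection{}
Fix a general $\lambda$. We restrict cycles on $X$ to $\Spec R$ by discarding
the components which miss the origin. This preserves rational equivalence. We
keep the same notation for the restricted cycles and for $W$.

\begin{Proposition}\label{second}
For every $i\in I$ there is an effective cycle $E_i'$ which avoids $W$ and
satisfies
\[
[V_i]=\sum_{h\in I\setminus\{i\}}[Z_{j(i),h}]+E_i'\qquad\text{in }A_3(R).
\]
\end{Proposition}

\begin{proof}
Put $j=j(i)$, and let $s,a,b,\eta,v$ be the data defining $z_i$. Set
\[
\theta=\lambda_j\psi/z_i,\qquad
\xi=x_j+\theta\,(b\times a),\qquad
\zeta=\eta+\theta b.
\]
Using $(b\times a)\cdot\eta=b\cdot(a\times\eta)$ and $(b\times a)\cdot b=0$, we
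get
\begin{equation}\label{identities}
\begin{aligned}
\xi\cdot\zeta&=x_j\cdot\eta+\theta z_i=(F_j'+\lambda_j\psi)+sF_j,\\
\xi+a\times\zeta&=v.
\end{aligned}
\end{equation}
Let $\tau$ be the coordinate on $\A^1$, and let $\mathcal V\subset X\times\A^1$
be defined by
\[
\xi+\tau\,(a\times\zeta)=0.
\]
The dot product of this triple with $\zeta$ is $\xi\cdot\zeta$. By
\eqref{identities}, one of the six equations of $X$ is therefore redundant on
$\mathcal V$. So $\mathcal V$ is defined by eight equations in
$\A^{11}\times\A^1$.

The fibre of $\mathcal V$ at $\tau=1$ is $X\cap\{v=0\}$. This equals $V_i$,
because $\psi\in(z_i)\subset(v)$. The fibre at $\tau=0$ is $V'=X\cap\{\xi=0\}$.
Since $z_0$ divides $\theta$, we have $\xi=x_j$ on $W$. Hence $V'$ avoids $W$.

Every component of $V'$ through the origin has dimension at least three. The
ring $R$ is factorial, so a closed subset of $\Spec R$ of dimension at least
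four contains a nonzero principal effective divisor. Such a subset meets $W$ in
dimension at least two. Thus $V'$ has dimension exactly three at the origin.

It follows that $\mathcal V$ is a four-dimensional complete intersection, flat
over $\A^1$, near the two points $(0,0)$ and $(0,1)$. Take the components of
$\mathcal V$ through these points, with their multiplicities, and close them up
in $X\times\PP^1$. Push the divisor of $\tau/(\tau-1)$ forward to $X$ and
restrict it to $\Spec R$. By~\cite[Theorem~1.4 and Lemma~1.7.2]{Fu} we obtain
\[
[V']=[V_i]\qquad\text{in }A_3(R).
\]

The scheme $\Pi=Y\cap\{x_j=0\}$ is defined by seven equations, and
$\Pi\cap\{z_h=0\}=Z_{j,h}$ has dimension three for every $h\in I$. Hence $\Pi$
is a four-dimensional complete intersection at the origin, and each $z_h$ is a
nonzerodivisor on it. The subscheme
\[
\Pi\cap\Big\{\prod_{h\in I\setminus\{i\}}z_h=0\Big\}
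\]
therefore has cycle $\sum_{h\in I\setminus\{i\}}[Z_{j,h}]$. Its ideal contains
$x_j$, $\theta$, $\psi$, and all the $F_l,F_l'$. So it is a subscheme of $V'$,
and we can take
\[
E_i'=[V']-\sum_{h\in I\setminus\{i\}}[Z_{j,h}].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem B]
Define
\[
\alpha=\sum_{i\in I}\sum_{l=1}^3[Z_{l,i}],\qquad
\alpha_0=\sum_{i\in I}[Z_{j(i),i}],\qquad
\beta=\sum_{i\in I}[V_i].
\]
The cycles $\alpha$ and $\alpha-\alpha_0$ are effective and avoid $W$, and
$\alpha$ is a nonzero cycle. Sum Propositions~\ref{first} and~\ref{second} over
$i\in I$. Each fibre of $j$ has $r$ elements, so in $A_3(R)$ we have
\[
d\alpha=\beta+\sum_iE_i,\qquad
\beta=r\alpha-\alpha_0+\sum_iE_i'.
\]
Since $r=d+2$, these give
\[
\alpha+(\alpha-\alpha_0)+\sum_i(E_i+E_i')=0\qquad\text{in }A_3(R).
\]
The left hand side is a nonzero effective cycle which avoids $W$.
\end{proof}

\section{Proof of Theorem A and Theorem C}

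We turn the cycle of Theorem B into a module whose class in the Grothendieck
group $G_0(R)$ is zero. Then we modify this module at the closed point. All
modules in the statements below are finitely generated.

\begin{Lemma}\label{move}
Let $R$ be the ring in~\ref{ring}. There is an $R$-module $L$ of dimension
three whose support avoids $W$ and whose class in $G_0(R)$ is zero.
\end{Lemma}

\begin{proof}
Let $\Gamma_e\subset G_0(R)$ be the subgroup generated by modules of dimension
at most $e$. A rational equivalence between $e$-dimensional cycles gives an
equality in $\Gamma_e/\Gamma_{e-1}$. By Theorem B there is a three-dimensional
module $L_1$ whose support avoids $W$ and whose class lies in $\Gamma_2$.

Call a module \emph{good} if it has dimension at most two and its support avoids
$W$. Let $G$ be the set of classes of good modules. It suffices to prove
$G=\Gamma_2$. We can then take $L=L_1\oplus L_2$, where $L_2$ is good of class
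$-[L_1]$.

First, $G$ is a subgroup. Let $R/\p$ be good, with $\p$ prime. By prime
avoidance, $\p$ contains a regular sequence $g_1,g_2,g_3$ which restricts to a
system of parameters on $W$. The module $R/(g_1,g_2,g_3)$ is good, and its class
is zero by the Koszul resolution. So $\p/(g_1,g_2,g_3)$ is good of class
$-[R/\p]$. Prime filtrations show that $G$ is closed under negatives.

Next, $G$ contains $\Gamma_0$. Let $e=1$ or $2$. We apply Chow's moving
lemma~\cite[Section~11.4]{Fu} on the smooth locus of $X$, which is a
quasi-projective fivefold with finite complement. It shows that every
$e$-dimensional cycle on $X$ is rationally equivalent to one which meets the
threefold $W$ in finitely many points. After restriction to $\Spec R$ this gives
$\Gamma_e\subset G+\Gamma_{e-1}$. Hence $G=\Gamma_2$.
\end{proof}

The next lemma is a form of the construction of Roberts and
Srinivas~\cite{RS}. It uses the following theorem of Thomason and
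Trobaugh~\cite[Key Proposition~5.2.2]{TT}. A perfect complex on an open subset
$U$ of a Noetherian affine scheme extends to a perfect complex on the whole
scheme if and only if its class in $K_0(U)$ extends.

\begin{Lemma}\label{modify}
Let $(R,\m)$ be a Gorenstein local ring of dimension $n\geq1$ with an isolated
singularity. Let $L$ be a module whose class in $G_0(R)$ is zero. Then there is
an exact sequence
\[
0\longrightarrow H\longrightarrow M\longrightarrow L\longrightarrow0
\]
in which $H$ has finite length and $M$ has finite projective dimension.
\end{Lemma}

\begin{proof}
Let $g_1,\dots,g_n$ be a system of parameters and put $J_e=(g_1^e,\dots,g_n^e)$.
Both $J_e$ and $R/J_e$ have finite projective dimension.

The punctured spectrum $U$ is regular, so $K_0(U)=G_0(U)$ and $L|_U$ is a
perfect complex of class zero. Hence there is a perfect complex $Q$ over $R$
with $Q|_U\cong L|_U$. We have
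\[
\Hom_{D(U)}(Q|_U,L|_U)
=\varinjlim_e\Hom_{D(R)}(J_e\otimes_R^{\mathbf L}Q,L).
\]
After replacing $Q$ by some $J_e\otimes_R^{\mathbf L}Q$, we get a morphism
$Q\to L$ which is an isomorphism on $U$.

Call a morphism $L\to C$ \emph{admissible} if the total homology of $C$ has
finite length and the cone of the morphism is perfect. The map from $L$ to the
cone of $Q\to L$ is admissible. It suffices to find an admissible morphism
$L\to H[1]$ with $H$ a module, because the corresponding extension $M$ is then
perfect.

Let $L\to C$ be admissible. If $C=0$, take $H=0$. Otherwise let $m$ be the
lowest degree with $H_m(C)\neq0$. Since $C$ is supported at $\m$,
\[
H_m(C)=\varinjlim_e\Hom_{D(R)}(R/J_e[m],C).
\]
So there is a morphism $(R/J_e)^{\oplus c}[m]\to C$ which is surjective on
$H_m$. Let $C'$ be its cone. The composite $L\to C'$ is admissible. The complex
$C'$ has no homology in degrees at most $m$, and it has the same homology as $C$
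in degrees greater than $m+1$. Repeating this step gives an admissible morphism
$L\to H[m]$, with $H$ a module and $m\geq1$.

Suppose that $m\geq2$. Because $R$ is Gorenstein, the injective hull of $R/\m$
is the increasing union of submodules isomorphic to the $R/J_e$. Embed $H$ in a
finite sum of copies of this hull. For large $e$ we obtain an embedding
$H\subset A=(R/J_e)^{\oplus c}$ under which our class in $\Ext^m_R(L,H)$ maps to
zero in $\Ext^m_R(L,A)$. The morphism therefore factors as
\[
L\longrightarrow(A/H)[m-1]\longrightarrow H[m].
\]
The second arrow has perfect cone $A[m]$, so the first arrow is admissible. We
continue until $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $R$ be the ring in~\ref{ring}. By Proposition~\ref{isolated} it is a
five-dimensional complete intersection with an isolated singularity. Apply
Lemma~\ref{modify} to the module $L$ of Lemma~\ref{move}. We get a module $M$ of
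finite projective dimension with $\Supp M=\Supp L$. This support has dimension
three and meets $W$ only at the closed point. Since $X$ contains $W$, the module
$N=R/(t_1,\dots,t_8)=\C[w_1,w_2,w_3]_{(w)}$ has dimension three, and
$M\otimes_RN$ has finite length.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $n=\dim R\leq4$. We may assume that $N=R/\q$ with $\q$ prime, and that
$\dim M\geq1$.

If $\dim M=n$, a finite free resolution of $M$ has positive Euler
characteristic. Then $\Supp M=\Spec R$, so $\dim N=0$.

If $\dim M=n-1$, we use MacRae's theorem~\cite{Mac}: the divisor of a torsion
module of finite projective dimension is principal. Thus $\Supp M$ contains the
zero set of one element of $\m$, so $\dim N\leq1$.

Suppose that $1\leq\dim M\leq n-2$. Then $n\geq3$, and $R$ is a normal domain.
We have $\q\neq0$, so $\dim N\leq n-1$. The inequality can now fail only if
$n=4$, $\dim M=2$, and $\dim N=3$. In that case $R$ is factorial, so $\q$ is
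principal. Since $M/\q M$ has finite length, this forces $\dim M\leq1$, a
contradiction.
\end{proof}

\begin{thebibliography}{SGA2}

\bibitem[D]{D} H.~Dao, \emph{Decent intersection and Tor-rigidity for modules
over local hypersurfaces}, Trans. Amer. Math. Soc. 365 (2013), 2803--2821.

\bibitem[DHM]{DHM} S.~P.~Dutta, M.~Hochster, and J.~E.~McLaughlin, \emph{Modules
of finite projective dimension with negative intersection multiplicities},
Invent. Math. 79 (1985), 253--291.

\bibitem[Fo]{Fo} H.-B.~Foxby, \emph{The MacRae invariant}, in Commutative
Algebra: Durham 1981, London Math. Soc. Lecture Note Ser. 72, 1982, 121--128.

\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection Theory}, second edition,
Springer, 1998.

\bibitem[H]{H} M.~Hochster, \emph{The dimension of an intersection in an ambient
hypersurface}, in Algebraic Geometry (Chicago, 1980), Lecture Notes in Math.
862, 1981, 93--106.

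\bibitem[KC]{KC} N.~KC, \emph{Modules with unbalanced support},
arXiv:2610.40854.

\bibitem[Mac]{Mac} R.~E.~MacRae, \emph{On an application of the Fitting
invariants}, J. Algebra 2 (1965), 153--169.

\bibitem[PS1]{PS1} C.~Peskine and L.~Szpiro, \emph{Dimension projective finie et
cohomologie locale}, Publ. Math. IH\'ES 42 (1973), 47--119.

\bibitem[PS2]{PS2} C.~Peskine and L.~Szpiro, \emph{Syzygies et multiplicit\'es},
C. R. Acad. Sci. Paris S\'er. A 278 (1974), 1421--1424.

\bibitem[RS]{RS} P.~C.~Roberts and V.~Srinivas, \emph{Modules of finite length
and finite projective dimension}, Invent. Math. 151 (2003), 1--27.

\bibitem[S]{S} J.-P.~Serre, \emph{Alg\`ebre locale. Multiplicit\'es}, Lecture
Notes in Math. 11, Springer, 1965.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux
coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)},
North-Holland, 1968.

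\bibitem[TT]{TT} R.~W.~Thomason and T.~Trobaugh, \emph{Higher algebraic
$K$-theory of schemes and of derived categories}, in The Grothendieck
Festschrift III, Progr. Math. 88, 1990, 247--435.

\end{thebibliography}

\end{document}
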